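\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hp}{{\mathbb R^2_+}}
\newcommand{\bfe}{{\bf e}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\omg}{\omega}
\newcommand{\bomg}{\bar\omega}
\newcommand{\calE}{\mathcal E}
\newcommand{\calD}{\mathcal D}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calR}{\mathcal R}
\newcommand{\calT}{\mathcal T}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{Stability of vortex quadrupoles and multi-vortex solutions with one odd symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
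For the 2D incompressible Euler equations in the half-plane, we prove that any finite sum of well-separated Lamb dipoles, with arbitrary signs and sizes and with ordered velocities, is stable for all positive times. The perturbation may change sign, and no moment of it needs to be finite. The same holds for all dipoles that are strict local maximizers of the natural energy--impulse functional. The main difficulty is that the impulse is not coercive for vorticity of mixed sign. We overcome this by showing that a suitable average of truncated energy--impulse functionals is almost monotone in time. We also show that nearly radial vortices of size $\delta$ and of arbitrary signs follow any scattering point vortex solution for all positive times, with error $O(\delta)$ in shape and $O(\delta^2)$ in velocity. In particular, separating quadrupoles are stable without odd-odd symmetry.
\end{abstract}

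\maketitle

\section{Introduction}

Planar ideal flows tend to organize themselves into a few coherent structures, such as nearly circular vortices and dipoles, which then travel with little change of shape. Their stability is usually proved by identifying them as maximizers of the kinetic energy under conserved constraints. For a dipole one works in the half-plane, and the decisive constraint is the impulse $\int x_2\omg\,dx$. It controls the vorticity only when the latter has one sign.

A quadrupole made of two dipoles moving apart has both signs in the half-plane. Choi--Jeong--Yao \cite{CJY} proved its stability by imposing a second odd symmetry and a sign condition. These reduce the problem to a nonnegative vorticity in a quadrant, whose impulse is monotone by a result of Iftimie--Sideris--Gamblin \cite{ISG}. In this paper we remove both assumptions, and we allow any number of vortices.

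\subsection{Main results}
We consider the Euler equations in $\Hp=\{x_2>0\}$, or equivalently in $\R^2$ with vorticity odd in $x_2$:
\begin{equation}\label{euler}
\partial_t\omg+u\cdot\nabla\omg=0,\qquad u=u[\omg]:=\nabla^\perp\psi[\omg],\qquad \psi[f](x):=\int_\Hp G(x,y)f(y)\,dy .
\end{equation}
Here $\nabla^\perp=(\partial_2,-\partial_1)$, $G(x,y)=\frac1{2\pi}\log\frac{|x-\bar y|}{|x-y|}$ and $\bar y=(y_1,-y_2)$. Solutions are the Yudovich solutions with data in $L^1\cap L^\infty$. We set
\[
K:=\nabla_x^\perp G,\qquad E[f]:=\frac12\int f\,\psi[f]\,dx,\qquad J_V[f]:=E[f]-V\int x_2f\,dx .
\]
We write $f^*$ for the symmetric decreasing rearrangement of $|f|$ in $\R^2$, and use the Lorentz norm $\|f\|_{L^{2,1}}:=\int_{\R^2}f^*(y)|y|^{-1}dy$. It controls the $L^2$ norm, and for each $p>2$,
\begin{equation}\label{interp}
\|f\|_{L^{2,1}}\le C_p\|f\|_{L^1}^{\alpha}\|f\|_{L^p}^{1-\alpha},\qquad \alpha=\tfrac{p-2}{2p-2}.
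\end{equation}
The norm of $L^1\cap L^{2,1}$ is the sum of the two norms.

Let $\bomg\ge0$ be nonzero and bounded, with bounded support. Put
\[
\calR(\bomg):=\Big\{f\ge0:\ \int(f-s)_+\,dx\le\int(\bomg-s)_+\,dx\ \text{ for all }s\ge0\Big\}.
\]
We call $\bomg$ an \emph{admissible dipole with velocity $V>0$} if
\begin{enumerate}
\item $\bomg(x-Vt\bfe_1)$ solves \eqref{euler};
\item there is $\eps_0>0$ such that every $f\in\calR(\bomg)$ with bounded support and $\|f-\bomg\|_{L^1}\le\eps_0$ satisfies $J_V[f]\le J_V[\bomg]$, with equality only for $x_1$-translates of $\bomg$.
\end{enumerate}
In this case we also call $-\bomg$ an admissible dipole, with velocity $-V$. \emph{Every Lamb dipole is admissible}, whatever its sign, radius and speed (Lemma \ref{lem:lamb}). So is any such traveling wave that is the unique maximizer, up to translations, in the variational problem of Burton--Nussenzveig Lopes--Lopes Filho \cite{BNL}.

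Our first result is the stability of sums of such dipoles.

\begin{theorem}\label{thm:dip}
Let $\bomg_1,\dots,\bomg_N$ be admissible dipoles of arbitrary signs, with velocities $V_1<\dots<V_N$. For each $\eps>0$ there exist $\delta,L>0$ with the following property. Suppose that $p_{i+1}-p_i\ge L$ for $1\le i<N$, and that $\omg_0\in L^1\cap L^\infty(\Hp)$ satisfies
\[
\Big\|\omg_0-\sum_{i}\bomg_i(\cdot-p_i\bfe_1)\Big\|_{L^1\cap L^{2,1}}\le\delta .
\]
Then there are $C^1$ functions $X_i$ with $X_i(0)=p_i$ such that for all $t\ge0$,
\[
\Big\|\omg(t)-\sum_{i}\bomg_i(\cdot-X_i(t)\bfe_1)\Big\|_{L^1\cap L^{2,1}}\le\eps,\qquad |\dot X_i(t)-V_i|\le\eps .
\]
\end{theorem}

The quadrupole of \cite[Theorem 1.1]{CJY} is the case $N=2$, $\bomg_2=-\bomg_1=\omg_L$, where $\omg_L$ is the Lamb dipole. Here the two dipoles need not be mirror images, and the perturbation has no sign, no symmetry in $x_1$ and no moment condition.

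Our second result concerns concentrated vortices. The point vortex system in $\Hp$ with nonzero circulations $\Gamma_1,\dots,\Gamma_N$ is
\begin{equation}\label{pv}
\dot z_i=F_i(z):=\frac{\Gamma_i}{4\pi z_{i,2}}\bfe_1+\sum_{j\ne i}\Gamma_jK(z_i,z_j).
\end{equation}
We say that a solution on $[0,\infty)$ \emph{scatters} if, as $t\to\infty$, we have $z_{i,2}\to h_i\in(0,\infty)$ and $\dot z_i\to V_i\bfe_1$ with distinct $V_i$. Then $V_i=\Gamma_i/(4\pi h_i)\ne0$, and we label the vortices so that $V_1<\dots<V_N$. No separation or ordering is required at $t=0$. Let $\calE[f]:=\iint f(x)f(y)\log\frac1{|x-y|}\,dxdy$.

\begin{theorem}\label{thm:conc}
Let $z(t)$ be a scattering solution of \eqref{pv} and let $A\ge1$. There exist $C,\delta_0>0$ such that the following holds for $0<\delta<\delta_0$. Let $\omg_0=\sum_i\Gamma_i\rho_i+\zeta_0$, where
\begin{gather}
0\le\rho_i\le A\delta^{-2},\qquad \int\rho_i\,dx=1,\qquad \supp\rho_i\subset \overline{B(z_i(0),\delta)},\label{H1}\\
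\Big|\int x\rho_i\,dx-z_i(0)\Big|\le A\delta^2,\qquad \calE[\rho_i^*]-\calE[\rho_i]\le A\delta^2,\label{H2}\\
\|\zeta_0\|_{L^1}\le A\delta^2|\log\delta|^{-1},\qquad\|\zeta_0\|_{L^\infty}\le A\delta^{-2}.\label{H3}
\end{gather}
Then there are $C^1$ curves $Z_i$ such that for all $t\ge0$,
\begin{gather}
\Big\|\omg(t)-\sum_i\Gamma_i\rho_i^*(\cdot-Z_i(t))\Big\|_{L^1}\le C\delta,\label{shape}\\
\frac{|Z_{i,1}(t)-z_{i,1}(t)|}{1+t}+|Z_{i,2}(t)-z_{i,2}(t)|+|\dot Z_i(t)-\dot z_i(t)|\le C\delta^2 .\label{position}
\end{gather}
\end{theorem}

Condition \eqref{H2} is automatic if $\rho_i$ is radially nonincreasing about $z_i(0)$, for instance a circular patch. The sign and the support of $\zeta_0$ are arbitrary.

Let $Q=(0,\infty)^2$ and $p\in Q$. Place circulation $1$ at $p$ and circulation $-1$ at $(-p_1,p_2)$. The first vortex moves along
\[
\mathcal O(p)=\{x\in Q:\ x_1^{-2}+x_2^{-2}=p_1^{-2}+p_2^{-2}\}
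\]
with $x_1\uparrow\infty$, and the second is its mirror image (see \cite{CJY}). This solution scatters, so Theorem \ref{thm:conc} gives forward stability of concentrated quadrupoles with only one symmetry. If the second symmetry is kept, we obtain both time directions.

\begin{corollary}\label{cor:quad}
Let $p\in Q$ and $A\ge1$. Let $\omg_0$ be odd in both variables, with $\omg_0|_Q=\rho+\zeta_0$ satisfying \eqref{H1}--\eqref{H3} at the point $p$. If $\delta<\delta_0(p,A)$, then for every $t\in\R$ there is a point $Z(t)$ with
\[
\|\omg(t)-\rho^*(\cdot-Z(t))\|_{L^1(Q)}\le C\delta,\qquad \operatorname{dist}(Z(t),\mathcal O(p))\le C\delta^2,
\]
where $C=C(p,A)$.
\end{corollary}

\subsection{Discussion}
Stability of one Lamb dipole under nonnegative perturbations is due to Abe--Choi \cite{AC}; see \cite{ACJ,LSZ} for refinements. Besides \cite{CJY}, the results closest to ours are the following.

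\begin{itemize}
\item Abe--Jeong--Yao \cite{AJY} proved stability of $N$ ordered Lamb dipoles for \emph{nonnegative} vorticity. Their perturbation is small in $L^2$ and in $L^1(x_2\,dx)$, with a priori bounds on the $L^1\cap L^\infty$ norm and the area of the support.

\item Abe--Choi--Jeong--Qin \cite{ACJQ} removed the sign condition for a \emph{single} Lamb dipole. They assume an $L^\infty$ bound, smallness in $L^2$ and $L^1(x_2\,dx)$, and smallness of $\int_{|x|>1}|x||\omg_0|\,dx$. Several dipoles of mixed signs, and more general dipoles, are proposed there as future problems \cite[\S1.4]{ACJQ}.

\item For concentrated vortices, Marchioro--Pulvirenti \cite{MP} justified the point vortex system on finite time intervals, and Meyer \cite{Me} reached long but finite times for nearly circular vortices. For infinite times, D\'avila--del Pino--Musso--Parmeshwar \cite{DPMP} constructed special odd-odd quadrupoles, and Zbarsky \cite{Zb} treated three self-similarly expanding vortices in $\R^2$. Cao--Wang \cite{CW} treated one vortex, or an opposite-signed pair, near a stable equilibrium in a bounded domain.
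\end{itemize}

By \eqref{interp}, the hypotheses of \cite[Theorem A]{AJY} and of \cite{ACJQ} imply ours. Theorem \ref{thm:dip} settles the mixed-sign problem of \cite{ACJQ} and covers all admissible profiles. Even for one Lamb dipole, it shows that neither moment condition is needed for stability in $L^1\cap L^2$. To our knowledge, Theorem \ref{thm:conc} is the first infinite-time stability result along general scattering solutions of \eqref{pv}. Corollary \ref{cor:quad} adds rates and sign-changing perturbations to the result on circular patches in \cite[Corollary 1.3]{CJY}.

In two respects our hypotheses are stronger than those of \cite{CJY}. First, we need $L^{2,1}$ in place of $L^2$. We thus cover the data of \cite[Theorem 1.1]{CJY} under an a priori $L^p$ bound with $p>2$; a bound of this kind is also assumed in \cite{AJY,ACJQ}. Second, \eqref{H2} holds (with a larger $A$) when $\rho_i$ is within $\delta^2$ of $\rho_i^*(\cdot-z_i(0))$ in $L^1$, whereas \cite[Theorem 1.2]{CJY} allows distance $\delta$. Both restrictions serve to keep stray vorticity slower than the main vortices. We make no claim about weighted norms of the perturbation, or about colliding dipoles, for which see \cite{Min}.

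\subsection{Overview of the proof strategy}
We transport each vortex and the perturbation separately, and surround the $i$-th vortex by a large moving triangle. Outside the triangles the fluid is slow. Hence a particle enters a triangle through its front side, leaves through its rear side, and never returns. If $d$ denotes its distance to the vortex, then $\int d^{-2}dt$ over the time spent outside the triangle is bounded. Moreover, a vortex only meets material shed by faster vortices, which allows an induction on the speed. Estimating interactions particle by particle in this way follows the Lagrangian bootstrap of \cite{AJY,ACJQ}.

\medskip\noindent\textbf{Stability of dipoles} (Theorem \ref{thm:dip}). The new ingredient is the averaged functional
\[
\calJ(t)=\int_R^\infty J_V\big[\omg(t)\one_{\{d<r\}}\big]\,\frac{dr}{r^3}.
\]
Vorticity of the dipole's own sign that moves outward increases $\calJ$, at a rate comparable to $y_2/d^3$ per unit mass. This reflects the observation of \cite{AJY} that filaments carry less energy than impulse. Our Key Lemma \ref{lem:key} shows that \emph{all} nonlocal interactions are bounded by a small multiple of this same weight. At short range, averaging in $r$ cancels one power of the singularity of the kernel. At long range, the symmetrization of Delort and Schochet \cite{De,Sch} gains one power of decay. Since $y_2/d^3\le d^{-2}$, any foreign particle costs only a constant times its mass, however high it travels. This is why no moments appear. Localized monotone quantities of this general type go back to Martel--Merle--Tsai \cite{MMT} for gKdV multi-solitons.

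\medskip\noindent\textbf{Stability of concentrated vortices} (Theorem \ref{thm:conc}). Stray vorticity of mass $m$ may have speed $\sqrt m/\delta$, so we must keep $m\ll\delta^2$. We show that the self-energy of \emph{each} vortex is conserved up to $O(\delta^2)$ for all time, by subtracting the point vortex Hamiltonian from a localized energy. As in \cite{Tu,Me,CW}, the logarithmic kernel then gives $m\lesssim\delta^2/|\log\delta|$. As in \cite{CJY}, the shape is controlled by an inequality of Yan--Yao \cite{YY}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains the estimates common to both theorems. Sections \ref{sec:dip} and \ref{sec:conc} prove Theorems \ref{thm:dip} and \ref{thm:conc}, and can be read independently.

\section{Kernel estimates and particle trajectories}\label{sec:prelim}

\subsection{Notations and kernel estimates}
Recall that $u$ is bounded and continuous, and that its flow consists of measure-preserving homeomorphisms with $C^1$ trajectories. Up to conjugation and a unimodular factor, $K(\cdot,y)$ is the holomorphic function $y_2/(\pi(x-y)(x-\bar y))$. Its second component is
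\[
K_2(x,y)=\frac{2(x_1-y_1)x_2y_2}{\pi|x-y|^2|x-\bar y|^2}.
\]
Since $\max\{|x-y|,y_2\}\le|x-\bar y|\le|x-y|+2x_2$, we get
\begin{equation}\label{kernel}
0\le G\le\frac{x_2}{|x-y|},\qquad |K|\le\frac{y_2}{|x-y||x-\bar y|},\qquad \max\Big\{|\nabla_xK|,\frac{|K_2|}{x_2}\Big\}\le\frac{y_2}{|x-y|^2|x-\bar y|}.
\end{equation}
Put $I[f](x):=\int|f(y)||x-y|^{-1}dy$. By \eqref{kernel} and rearrangement,
\begin{equation}\label{Ibound}
|u[f]|\le I[f],\qquad|\psi[f]|\le x_2I[f],\qquad \|I[f]\|_{L^\infty}\le\|f\|_{L^{2,1}}\le4\|f\|_{L^1}^{1/2}\|f\|_{L^\infty}^{1/2}.
\end{equation}
Also $\int f\,u_2[f]\,dx=0$, because $K_2$ is antisymmetric. The next lemma is the half-plane form of the symmetrization in \cite{De,Sch}.

\begin{lemma}\label{lem:sym}
Let $f\in L^1\cap L^\infty$ vanish outside $\Omega\subset\Hp$. Let $w$ be a vector field with $|w(x)-w(z)|\le\lambda|x-z|$ and $|w_2(x)|\le\lambda x_2$ for $x,z\in\Omega$. Then $|\int f\,w\cdot\nabla\psi[f]\,dx|\le\lambda\|f\|_{L^1}^2$.
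\end{lemma}
\begin{proof}
The integral equals
\[
\frac1{4\pi}\iint f(x)f(z)\left[\frac{(w(x)-\overline{w(z)})\cdot(x-\bar z)}{|x-\bar z|^2}-\frac{(w(x)-w(z))\cdot(x-z)}{|x-z|^2}\right]dxdz,
\]
and $|w(x)-\overline{w(z)}|\le\lambda|x-z|+2\lambda z_2\le3\lambda|x-\bar z|$.
\end{proof}

\subsection{Particle trajectories}
Let $V_1<\dots<V_N$ be nonzero, and let $v>0$ be the smallest of the numbers $|V_i|$ and $V_{i+1}-V_i$. We say that $j$ is \emph{ahead of} $i$ if $V_j/V_i>1$. Given $R\ge1$, $L\ge100R$ and $X_i\in C^1([0,T])$, define
\[
d_i(t,x):=|x_1-X_i(t)|+x_2,\qquad\calT_i(t):=\{d_i(t,\cdot)<R\},\qquad\ell(t):=\frac{L+vt}4 .
\]
In this subsection we assume that on $[0,T]$,
\begin{equation}\label{S}
X_{i+1}(0)-X_i(0)\ge L,\qquad|\dot X_i-V_i|\le\frac v{10},\qquad|u|\le\frac v{10}\ \text{ outside }\bigcup_j\calT_j(t).
\end{equation}

\begin{lemma}\label{lem:traj}
The region $\{R\le d_i\le\ell\}$ meets none of the triangles $\calT_j$. Along any particle trajectory the following hold.
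\begin{enumerate}
\item[(a)] $\int_0^T\one_{\{d_i\ge R\}}d_i^{-2}\,dt\le4/v$.
\item[(b)] If the particle starts in $\calT_i(0)$, it never returns to $\calT_i$ after leaving it, and $\dot d_i\ge v/2$ whenever $R\le d_i\le\ell$.
\item[(c)] If it starts in $\calT_j(0)$, where $j\neq i$ is not ahead of $i$, then $d_i\ge\ell$ at all times.
\end{enumerate}
\end{lemma}
\begin{proof}
By reflection in $x_1$ we may assume $V_i>0$. Let $S^\pm:=x_2\pm(x_1-X_i)$, so that $d_i=\max\{S^+,S^-\}$. On $\calT_i$ both $S^\pm$ are less than $R$. For $j\ne i$ we have $|X_j-X_i|\ge L+\frac45vt$. Hence on $\calT_j$ we have $S^+>\ell$ and $S^-<0$ if $j>i$, and $S^->\ell$ and $S^+<0$ if $j<i$. Thus the two strips $\{R\le S^\pm\le\ell\}$ meet no triangle, which proves the first claim. By \eqref{S},
\[
\dot S^+\le-\tfrac7{10}v\ \text{ in }\{R\le S^+\le\ell\},\qquad \dot S^-\ge\tfrac7{10}v>\dot\ell\ \text{ in }\{R\le S^-\le\ell\}.
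\]
Therefore each of the conditions $S^+<R$, $S^+\le\ell$, $S^-\ge R$, $S^-\ge\ell$ persists once it holds. In particular, the times spent in each strip form an interval, and the integral in (a) is at most
\[
2\cdot\frac{10}{7vR}+\int_0^\infty\ell^{-2}dt\le\frac4v .
\]
In (b), $S^+<R$ for all times. So $d_i\ge R$ exactly when $S^-\ge R$, and then $d_i=S^-$. In (c) we have $j<i$, so $S^->\ell$ initially.
\end{proof}

Suppose now that $\omg=\sum_j\theta_j+\zeta$, where every term is transported by $u$ and $\theta_j(0)$ vanishes outside $\calT_j(0)$. Define
\[
f_i:=|\zeta|+\sum_{j\ne i}|\theta_j|,\qquad m_j(t):=\int_{\Hp\setminus\calT_j(t)}|\theta_j(t)|\,dx,\qquad\beta_i(t):=\|\zeta\|_{L^1}+\sum_{j\text{ ahead of }i}m_j(t).
\]
The functions $m_j$ are nondecreasing by (b).

\begin{corollary}\label{cor:mass}
For $0\le t\le T$,
\[
\int_{\{d_i<\ell\}}f_i(t)\,dx\le\beta_i(t),\qquad\int_0^t\!\!\int_{\{R\le d_i<\ell\}}\frac{f_i}{d_i^2}\le\frac4v\beta_i(t),\qquad\int_0^t\!\!\int_{\{d_i\ge R\}}\frac{|\theta_i|}{d_i^2}\le\frac4vm_i(t).
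\]
\end{corollary}
\begin{proof}
By (b), the particles of $\theta_j$ lying in $\calT_j$ at time $t$ were in $\calT_j$ at all earlier times. They contribute to none of the integrals. By (c), neither do the particles of $\theta_j$ when $j\ne i$ is not ahead of $i$. The remaining particles carry mass at most $\beta_i(t)$ for $f_i$, and $m_i(t)$ for $\theta_i$. Apply (a) to each of them.
\end{proof}

\section{Stability for dipoles of mixed signs}\label{sec:dip}

In this section $d(x):=|x_1|+x_2$ and $f_r:=f\one_{\{d<r\}}$.

\subsection{Lamb dipoles}
Let $c_L$ be the first positive zero of the Bessel function $\mathrm J_1$. In polar coordinates, the Lamb dipole is
\[
\omg_L=-\frac{2c_L}{\mathrm J_0(c_L)}\,\mathrm J_1(c_Lr)\sin\vartheta\,\one_{\{r\le1\}} .
\]
For $a,b>0$, the rescaled dipole $\omg_L^{a,b}:=b\,\omg_L(\cdot/a)$ travels with velocity $ab=C_L\|\omg_L^{a,b}\|_{L^2}$, where $C_L=(c_L\sqrt\pi)^{-1}$. We use the sharp energy inequality (\cite{Bu}, \cite[Corollary 2.5]{AJY}, \cite[Theorem 1.4]{ACJ}): if $0\le f\in L^2$ has finite impulse, then
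\begin{equation}\label{sharp}
E[f]\le C_L\|f\|_{L^2}\int x_2f\,dx,
\end{equation}
and equality holds exactly when $f=0$ or $f$ is an $x_1$-translate of some $\omg_L^{a,b}$.

\begin{lemma}\label{lem:lamb}
Each $\bomg=\omg_L^{a,b}$ is an admissible dipole with velocity $V=ab$.
\end{lemma}
\begin{proof}
Let $f\in\calR(\bomg)$ have bounded support and satisfy $\|f-\bomg\|_{L^1}\le\frac12\|\bomg\|_{L^1}$, so that $f\ne0$. The definition of $\calR(\bomg)$ gives $\|f\|_{L^p}\le\|\bomg\|_{L^p}$ for $p=1,2,\infty$. By \eqref{sharp}, $J_V[f]\le0=J_V[\bomg]$. If equality holds, then $f$ is a translate of some $\omg_L^{a',b'}$ with $a'b'=ab$. The $L^\infty$ bound gives $a'\ge a$, and the $L^1$ bound gives $a'\le a$.
\end{proof}

\subsection{An energy estimate}
Let $\bomg\ge0$ be admissible with velocity $V$, and supported in $\{d<R\}$. Define
\[
\calD[\theta]:=\int_R^\infty\big(J_V[\bomg]-J_V[\theta_r]\big)\frac{dr}{r^3}.
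\]

\begin{lemma}\label{lem:coer}
For each $\eps>0$ there is $\kappa(\eps)>0$ with the following property. If $\theta\ge0$ is equimeasurable with $\bomg$ and
\[
\int(\theta-\bomg)\arctan x_1\,dx=0,\qquad\|\theta-\bomg\|_{L^1}\le\eps_0,\qquad\calD[\theta]\le\kappa(\eps),
\]
then $\|\theta-\bomg\|_{L^1}\le\eps$.
\end{lemma}
\begin{proof}
For $r\ge R$ we have $\theta_r\in\calR(\bomg)$ and $\|\theta_r-\bomg\|_{L^1}\le\eps_0$. So the integrand of $\calD[\theta]$ is nonnegative. Suppose that $\theta^n$ satisfy the hypotheses with $\calD[\theta^n]\to0$. It suffices to show that a subsequence converges to $\bomg$ in $L^1$.

Choose $r_n\in[R,2R]$ such that $g_n:=\theta^n_{r_n}$ satisfies $J_V[g_n]\to J_V[\bomg]$. The set of $g\in\calR(\bomg)$ supported in $\{d\le2R\}$ with $\|g-\bomg\|_{L^1}\le\eps_0$ is convex, closed and bounded in $L^2$. The functional $J_V$ is weakly continuous on it, since $G$ is square integrable on bounded sets. Hence a subsequence of $g_n$ converges weakly to a maximizer, which must be $g=\bomg(\cdot-\tau\bfe_1)$ for some $\tau$.

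Since $\|g_n\|_{L^2}\le\|g\|_{L^2}$, the convergence is strong in $L^2$, and therefore in $L^1$. Since $\theta^n\ge g_n$ and $\int\theta^n=\int g$, we also have $\theta^n\to g$ in $L^1$. Then $\int(g-\bomg)\arctan x_1\,dx=0$, which forces $\tau=0$.
\end{proof}

\subsection{Almost monotonicity}
The following function measures how a unit vortex at $y$ changes $J_V[f_r]$:
\[
\Lambda_r(y):=\int f_r(x)\,K(x,y)\cdot\nabla\big(\psi[f_r]-Vx_2\big)\,dx .
\]

\begin{lemma}[Key Lemma]\label{lem:key}
Let $M,R\ge1$ and $V>0$. Let $f\in L^1\cap L^\infty$ be of any sign, with $\|f\|_{L^1\cap L^{2,1}}+V\le M$. If $d(y)>R$, then
\[
\int_R^{d(y)}|\Lambda_r(y)|\,\frac{dr}{r^3}\le C_0M^2\Big(I[f](y)+\frac1R\Big)\frac{y_2}{d(y)^3},
\]
where $C_0$ is a universal constant.
\end{lemma}
\begin{proof}
Put $s=d(y)$, and split the range of $r$ into two parts.

\step{Case 1.} $s/4\le r\le s$. We use $|\nabla(\psi[f_r]-Vx_2)|\le M$ and $|K|\le y_2|x-y|^{-2}$. A point $x$ contributes only when $d(x)<r\le s$, and this range of $r$ has length at most $2|x-y|$. By Fubini's theorem, this part is at most
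\[
\frac{64}{s^3}\,M\int|f(x)|\,\frac{y_2}{|x-y|^2}\,2|x-y|\,dx=128M\,I[f](y)\,\frac{y_2}{s^3}.
\]

\step{Case 2.} $R\le r<s/4$. On the convex set $\{d<r\}$ we have $|x-y|\ge s/2$. By \eqref{kernel}, $w=K(\cdot,y)$ satisfies the hypotheses of Lemma \ref{lem:sym} there, with $\lambda=8y_2s^{-3}$. Hence
\[
|\Lambda_r(y)|\le\lambda M^2+V\lambda rM\le2\lambda M^2r .
\]
This part is therefore at most $16M^2R^{-1}y_2s^{-3}$.
\end{proof}

We return to the setting of Theorem \ref{thm:dip}, with $\delta\le1$. Write $\omg=\sum_i\theta_i+\zeta$, where each term is transported by $u$ and $\theta_i(0)=\bomg_i(\cdot-p_i\bfe_1)$. Then $\theta_i(t)$ is equimeasurable with $\bomg_i$, and $\|\zeta(t)\|_{L^1\cap L^{2,1}}\le\delta$. Define $X_i(t)$ by
\begin{equation}\label{center}
\int\theta_i(t,x)\arctan(x_1-X_i(t))\,dx=\int\bomg_i(x)\arctan x_1\,dx .
\end{equation}
The left side is strictly monotone in $X_i$. So this defines a $C^1$ function on $[0,\infty)$ with $X_i(0)=p_i$. We set
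\[
M:=1+\sum_j\big(|V_j|+\|\bomg_j\|_{L^1\cap L^{2,1}}\big),\qquad\eta:=\min\Big\{\frac v{10},\frac{v^2}{4C_0M^2}\Big\},
\]
and fix $R\ge1$ so large that every $\bomg_j$ is supported in $\{d<R\}$ and
\begin{equation}\label{Rchoice}
\frac1R+\sum_j\sup_{\{d\ge R\}}I[\bomg_j]\le\frac\eta2 .
\end{equation}
For $V_i>0$, let $\calD_i(t):=\calD[\theta_i(t,\cdot+X_i(t)\bfe_1)]$, computed with $\bomg=\bomg_i$. The symmetry $\omg\mapsto-\omg(-x_1,x_2)$ preserves \eqref{euler} and the class of admissible dipoles, and reverses velocities. For $V_i<0$ we apply it before defining $\calD_i$.

\begin{proposition}\label{prop:mono}
Suppose that $L\ge100R$, that \eqref{S} holds on $[0,T]$, and that $I[\omg]+R^{-1}\le\eta$ outside $\bigcup_j\calT_j(t)$. Then
\[
\calD_i(t)\le C_1\big(\beta_i(t)+L^{-1}\big)\quad\text{for }0\le t\le T,
\]
where $C_1$ depends only on $M$ and $v$.
\end{proposition}
\begin{proof}
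We may assume $V:=V_i>0$. We write $d=d_i$ and define truncations with this function. Let $\Phi(s):=\frac12\max\{s,R\}^{-2}$ and
\[
\calJ(t):=\int_R^\infty J_V[\omg_r]\frac{dr}{r^3}=\frac12\iint\Phi\big(\max\{d(x),d(z)\}\big)G(x,z)\omg(x)\omg(z)\,dxdz-V\int\Phi(d)\,x_2\,\omg\,dx .
\]
We differentiate in Lagrangian coordinates. Along trajectories, the two integrands are Lipschitz in time, with derivatives bounded by $C|x-z|^{-1}$ and $C$. Also, for almost every $(t,x,z)$ the numbers $d(x)$, $d(z)$, $R$ are distinct. Thus $\calJ$ is Lipschitz, and for almost every $t$,
\[
\dot\calJ=\int_{\{d>R\}}\omg(y)\,\frac{\dot d}{d^3}\big(Vy_2-\psi[\omg_{d(y)}](y)\big)\,dy+\int_R^\infty\!\!\int\omg_r\,u\cdot\nabla\big(\psi[\omg_r]-Vx_2\big)\,dx\,\frac{dr}{r^3},
\]
where $\dot d=(\partial_t+u\cdot\nabla)d$. In the last integral, the part $u[\omg_r]$ of $u$ contributes nothing, because $u[\omg_r]\cdot\nabla\psi[\omg_r]=0$ and $\int\omg_ru_2[\omg_r]=0$. Therefore
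\[
\dot\calJ=\int_{\{d>R\}}\omg\,q\,dy,\qquad q(y):=\frac{\dot d}{d^3}\big(Vy_2-\psi[\omg_{d(y)}](y)\big)+\int_R^{d(y)}\Lambda_r(y)\frac{dr}{r^3},
\]
where $\Lambda_r$ is formed with $f=\omg(t)$.

By \eqref{Ibound} and Lemma \ref{lem:key}, we have $|q|\le Cy_2d^{-3}\le Cd^{-2}$ on $\{d>R\}$. The region $\{R<d<\ell\}$ lies outside the triangles. At points of this region where $\theta_i\ne0$, Lemma \ref{lem:traj}(b) gives
\[
q\ge\frac{y_2}{d^3}\Big(\frac v2(V-\eta)-C_0M^2\eta\Big)\ge0 .
\]
Since $\theta_i\ge0$, we obtain
\[
\dot\calJ\ge-C\int_{\{R<d<\ell\}}\frac{f_i}{d^2}\,dy-\frac C{\ell^2}.
\]
By Corollary \ref{cor:mass}, $\calJ(t)\ge\calJ(0)-C(\beta_i(t)+L^{-1})$.

It remains to replace $\omg$ by $\theta_i$. We have $E[g]-E[h]=\frac12\int(g-h)\psi[g+h]$. So \eqref{Ibound} gives $|J_V[\omg_r]-J_V[(\theta_i)_r]|\le C\int_{\{d<r\}}x_2f_i\,dx$. Integrating in $r$ and using Corollary \ref{cor:mass} again,
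\[
\Big|\calJ(t)+\calD_i(t)-\frac{J_V[\bomg_i]}{2R^2}\Big|\le C\int\frac{f_i}{\max\{d,R\}}\,dx\le C\big(\beta_i(t)+L^{-1}\big).
\]
Since $\calD_i(0)=0$ and $\beta_i$ is nondecreasing, the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dip}}
Let $a_j(t):=\|\theta_j(t)-\bomg_j(\cdot-X_j(t)\bfe_1)\|_{L^1}$. This function is continuous, vanishes at $t=0$, and satisfies $m_j\le a_j$.

\step{Step 1.} Consequences of smallness.

Suppose that at some time $a_j\le\eps_*$ and $X_{j+1}-X_j\ge L$ for all $j$, where $\delta,L^{-1}\le\eps_*$ and $\eps_*$ is small. By \eqref{Ibound},
\begin{equation}\label{close}
\Big\|\omg-\sum_j\bomg_j(\cdot-X_j\bfe_1)\Big\|_{L^1\cap L^{2,1}}\le C\eps_*^{1/2}.
\end{equation}
Let $w(x):=(1+x_1^2)^{-1}$. Differentiating \eqref{center} gives
\[
\dot X_j-V_j=\frac{\int\theta_j\,w(\cdot-X_j\bfe_1)\,(u_1-V_j)\,dx}{\int\theta_j\,w(\cdot-X_j\bfe_1)\,dx}.
\]
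Since $\bomg_j$ is a traveling wave, $\int\bomg_jw\,(u_1[\bomg_j]-V_j)\,dx=0$. On the support of $\bomg_j(\cdot-X_j\bfe_1)$, the other dipoles induce a velocity $O(L^{-1})$. Hence $|\dot X_j-V_j|\le C\eps_*^{1/2}$.

We now fix $\eps_*$, smaller than the constants $\eps_0$ of all the dipoles, so small that the right side of \eqref{close} is at most $\min\{\eps,\eta/2\}$ and
\begin{equation}\label{speed}
|\dot X_j-V_j|\le\min\{\eps,v/20\}.
\end{equation}
By \eqref{Rchoice} and \eqref{close}, we then have $I[\omg]+R^{-1}\le\eta$ outside the triangles.

\step{Step 2.} Fixing the parameters.

Let $\kappa_i$ be the function given by Lemma \ref{lem:coer} for the $i$-th dipole. Choose $\eps_j\in(0,\eps_*]$, in order of increasing $|V_j|$, so that
\[
C_1N\eps_j\le\tfrac12\kappa_i(\eps_i/2)\quad\text{whenever }|V_i|<|V_j|.
\]
Then choose $\delta,L^{-1}\le\eps_*$ with $L\ge100R$ and $C_1(\delta+L^{-1})\le\frac12\min_i\kappa_i(\eps_i/2)$.

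\step{Step 3.} The bootstrap.

Consider the conditions $a_j\le\eps_j$ and $|\dot X_j-V_j|\le v/10$ for all $j$. By Step 1 they hold strictly at $t=0$. Suppose they hold on $[0,T]$. Then $X_{j+1}-X_j\ge L$ there, so Step 1 gives \eqref{speed} and the hypotheses of Proposition \ref{prop:mono}. Consequently
\[
\calD_i(t)\le C_1\Big(\delta+L^{-1}+\sum_{j\text{ ahead of }i}\eps_j\Big)\le\kappa_i(\eps_i/2).
\]
By \eqref{center}, Lemma \ref{lem:coer} applies and gives $a_i\le\eps_i/2$. Both conditions are thus strictly improved, so they hold for all $t\ge0$. The theorem follows from \eqref{close} and \eqref{speed}.\qed

\section{Orbital stability for concentrated vortices}\label{sec:conc}

Throughout this section $\sigma:=\delta^2/|\log\delta|$, and $\calE_W[f]:=\iint W(|x-y|)f(x)f(y)\,dxdy$.

\subsection{Concentration from the self-energy}
We need the following special case of \cite[Theorem 1.1]{YY}.

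\begin{theorem}[Yan--Yao]\label{thm:yy}
Let $W\in C^1((0,\infty))$ satisfy $W(|\cdot|)\in L^1_{loc}(\R^2)$, $W'<0$ and $\sup_{0<s<1}W'(s)/s<0$. There is $c_W>0$ such that if $0\le\theta\le A$, $\int\theta=1$ and $\supp\theta^*\subset\overline{B(0,1)}$, then
\[
\calE_W[\theta^*]-\calE_W[\theta]\ge c_WA^{-1}\inf_{a\in\R^2}\|\theta-\theta^*(\cdot-a)\|_{L^1}^2 .
\]
\end{theorem}

\begin{lemma}\label{lem:static}
Fix $A,B,D\ge1$ and let $k(s):=\log_+(D/s)$. Suppose that $0\le\theta\le A\delta^{-2}$, $\int\theta=1$, $\supp\theta^*\subset\overline{B(0,\delta)}$, and $\calE_k[\theta^*]-\calE_k[\theta]\le B\delta^2$. If $\delta$ is small, then there is $a\in\R^2$ with
\[
\|\theta-\theta^*(\cdot-a)\|_{L^1}\le C\delta,\qquad\int_{|x-a|>9\delta}\theta\,\min\{|x-a|,D\}\,dx+\int_{|x-a|>\sqrt\delta/2}\theta\,dx\le C\sigma ,
\]
where $C=C(A,B,D)$.
\end{lemma}
\begin{proof}
Write $k=\log\frac D{2\delta}+k_1-k_2$, where $k_1(s)=\log_+\frac{2\delta}s$ and $k_2(s)=\log_+\frac{\min\{s,D\}}{2\delta}$. Since $\calE_{k_2}[\theta^*]=0$,
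\begin{equation}\label{split}
\big(\calE_{k_1}[\theta^*]-\calE_{k_1}[\theta]\big)+\calE_{k_2}[\theta]\le B\delta^2 .
\end{equation}
The first term is nonnegative by the Riesz rearrangement inequality \cite[Theorem 3.7]{LL}.

Let $W(s):=k_1(s)-(1-2\delta/s)_+$. For small $\delta$ we have $0\le(1-2\delta/s)_+\le k_2(s)$. So \eqref{split} gives $\calE_W[\theta^*]-\calE_W[\theta]\le B\delta^2$. The rescaled kernel $W(\delta s)$ is independent of $\delta$, and its derivative is $-\min\{s^{-1},2s^{-2}\}$. Theorem \ref{thm:yy}, applied to $\delta^2\theta(\delta\,\cdot)$, yields a point $a$ satisfying the first estimate.

In particular, $B(a,\delta)$ contains at least half of the mass of $\theta$. For $y$ in this ball and $|x-a|\ge3\delta$, we have $|x-y|\ge\frac23|x-a|$. Thus \eqref{split} implies
\[
\int\theta(x)\log_+\frac{\min\{|x-a|,D\}}{3\delta}\,dx\le2B\delta^2 .
\]
The logarithm exceeds $\frac13|\log\delta|$ when $|x-a|>\sqrt\delta/2$. Also, $s/\log(s/3\delta)$ is increasing for $s\ge9\delta$, so it is at most $C/|\log\delta|$ on $[9\delta,D]$. These two facts give the second estimate.
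\end{proof}

\subsection{Proof of Theorem \ref{thm:conc}}
Constants depend only on the solution $z$, the circulations and $A$, and $\delta$ is taken small in terms of these. Write $\omg=\sum_i\theta_i+\zeta$, where each term is transported by $u$ and $\theta_i(0)=\Gamma_i\rho_i$.

\step{Step 1.} Fixing the parameters and the bootstrap hypotheses.

The heights $z_{i,2}$ stay in some interval $[h_-,h_+]\subset(0,\infty)$, and $|z_i-z_j|\ge C^{-1}(1+t)$ for $i\neq j$. Let
\[
R:=\max\Big\{4(1+h_+),\ \frac{80}v\sum_j|\Gamma_j|\Big\},\qquad L:=100R .
\]
Choose $T_0>0$ such that $|\dot z_i-V_i\bfe_1|\le v/20$ and $z_{i+1,1}-z_{i,1}\ge2L$ for $t\ge T_0$. Choose a $C^1$ function $r(t)\in(0,2R]$ with $10r\le\min_{i\neq j}|z_i-z_j|$ and $r=2R$ for $t\ge T_0$. Put $r_0:=\frac14\min\{\inf r,h_-\}$.

Fix a smooth function $0\le\chi\le1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We define $Z_i(t)$ implicitly by
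\begin{equation}\label{Zdef}
\int c_i\,(x-Z_i)\,dx=0,\qquad c_i:=\chi_i\omg,\qquad\chi_i:=\chi\Big(\frac{|x-Z_i|}{r(t)}\Big).
\end{equation}
At $t=0$, as a function of $Z_i\in B(z_i(0),r_0)$, the integral equals $\Gamma_i(\int x\rho_i\,dx-Z_i)+O(\sigma)$ in $C^1$. So it has a zero with $|Z_i(0)-z_i(0)|\le C\delta^2$.

Let $n_i(t):=\int_{|x-Z_i|>\sqrt\delta}|\theta_i|\,dx$. The bootstrap hypotheses on $[0,T]$ are
\begin{gather}
|Z_{i,1}-z_{i,1}|\le\delta(1+t),\qquad|Z_{i,2}-z_{i,2}|\le\delta,\label{B1}\\
n_i\le\delta^2|\log\delta|^{-1/2},\qquad\int|\theta_i|\min\{|x-Z_i|,1\}^2dx\le200|\Gamma_i|\delta^2 .\label{B2}
\end{gather}
They hold strictly at $t=0$. While they hold, the Jacobian of \eqref{Zdef} with respect to $Z_i$ is $-\Gamma_i\,\mathrm{Id}+O(\delta^2)$, so $Z_i$ continues as a $C^1$ curve. It suffices to improve \eqref{B1}--\eqref{B2}, and to prove \eqref{shape}--\eqref{position} on $[0,T]$, with constants independent of $T$.

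\step{Step 2.} Consequences of the bootstrap hypotheses.

The stray vorticity $\nu:=|\zeta|+\sum_j|\theta_j|\one_{\{|x-Z_j|>\sqrt\delta\}}$ satisfies, by \eqref{Ibound},
\begin{equation}\label{nu}
\|\nu\|_{L^1}\le C\delta^2|\log\delta|^{-1/2},\qquad\|I[\nu]\|_{L^\infty}\le C|\log\delta|^{-1/4}.
\end{equation}
In particular, $I[\omg]\le C$ outside $\bigcup_jB(Z_j,r_0)$.

We have $\gamma_i:=\int c_i\,dx=\Gamma_i+O(\delta^2)$ and $\int|c_i||x-Z_i|^2dx\le C\delta^2$. By \eqref{Zdef} and Taylor's formula,
\begin{equation}\label{taylor}
\Big|\int c_i\varphi\,dx-\Gamma_i\varphi(Z_i)\Big|\le C\delta^2\|\varphi\|_{C^2(B(Z_i,2r)\cap\Hp)} .
\end{equation}
Split $c_i=c_i'+c_i''$ with $c_i':=c_i\one_{B(Z_i,r_0)}$. Then $|c_i''|\le\nu$. Hence \eqref{taylor} also holds for $c_i'$, with the norm of $C^2(B(Z_i,r_0))$.

For $j\ne i$ we have $|Z_i-Z_j|\ge9r$. Points $x\in\supp\chi_i$ and $y\in\supp\chi_j$ have bounded heights and satisfy $|x-y|\ge C^{-1}(1+t)$. For such points, the formula $G=\frac1{4\pi}\log(1+4x_2y_2|x-y|^{-2})$ and the formula for $K_2$ show that
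\begin{equation}\label{far}
G,\ K_2/x_2\ \text{ and their derivatives of any fixed order are }O((1+t)^{-2}).
\end{equation}
Each horizontal derivative of $G$ gains a further factor $(1+t)^{-1}$.

All errors will be measured by
\[
b_i(t):=\frac{\delta^2}{(1+t)^2}+\int_{|y-Z_i|\ge r}\frac{\nu(y)}{|y-Z_i|^2}\,dy\le C\delta^2 .
\]

\step{Step 3.} The motion of the centers.

Fix $i$, and drop it from $c,\Gamma,\gamma,Z,b$. Let $\Psi(t,x):=\sum_{j\ne i}\Gamma_jG(x,Z_j(t))$. On $\supp\chi_i$, write $u=u[c]+\nabla^\perp\Psi+w$. We claim that
\begin{equation}\label{w}
\int|c||w|\,dx\le C\delta^2,\qquad\Big|\int c\,w_2\,dx\Big|+\Big|\int c\,w\cdot\nabla\psi[c]\,dx\Big|\le Cb .
\end{equation}
Indeed, $w$ is the sum of the fields $u[c_j]-\Gamma_jK(\cdot,Z_j)$, $j\ne i$, and of $u[\omg']$, where $\omg':=(1-\sum_j\chi_j)\omg$. For the former fields, \eqref{taylor} and \eqref{far} bound the size, the Lipschitz constant and the second component divided by $x_2$, all by $C\delta^2(1+t)^{-2}$. Lemma \ref{lem:sym} then gives \eqref{w} for them.

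For $u[\omg']$, note that $|\omg'|\le\nu\one_{\{|y-Z|\ge r\}}$. It therefore suffices to show that for $|y-Z|\ge r$, the field $k_y:=K(\cdot,y)$ satisfies
\[
\int|c||k_y|\,dx\le C,\qquad\Big|\int c\,(k_y)_2\,dx\Big|+\Big|\int c\,k_y\cdot\nabla\psi[c]\,dx\Big|\le\frac C{|y-Z|^2}.
\]
If $|y-Z|\ge4r$, this follows from \eqref{kernel} and Lemma \ref{lem:sym}. If $r\le|y-Z|\le4r$, then $k_y$ is bounded in $C^1(B(Z,r_0))$ and $\int|c''||k_y|\le I[\nu](y)\le C$. This handles the first two integrals. The third equals
\[
\int c'k_y\cdot\nabla\psi[c']+\int c'k_y\cdot\nabla\psi[c'']+\int c''k_y\cdot\nabla\psi[c].
\]
These terms are bounded, respectively, by Lemma \ref{lem:sym}, by \eqref{nu}, and because $I[c]\le C$ on $\supp c''$. This proves \eqref{w}.

Next, $\partial_tc+\nabla\cdot(cu)=g$, where $g:=\omg(\partial_t+u\cdot\nabla)\chi_i$. This source is supported in $\{r\le|x-Z|\le2r\}$, so $\|g\|_{L^1}\le C(1+|\dot Z|)b$. Differentiating \eqref{Zdef} gives
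\[
\gamma\dot Z=\int c\,u\,dx+\int g\,(x-Z)\,dx .
\]
By antisymmetry,
\[
\int c\,u[c]\,dx=\frac{\bfe_1}{2\pi}\iint c(x)c(y)\frac{x_2+y_2}{|x-\bar y|^2}\,dxdy=\Big(\frac{\Gamma^2}{4\pi Z_2}+O(\delta^2)\Big)\bfe_1 .
\]
Here we used \eqref{taylor} for the $c'$--$c'$ interaction, and bounded the rest by $C\int|c''|I[c]\le C\delta^2$. We treat $\int c\,\nabla^\perp\Psi$ by \eqref{taylor} and \eqref{far}, and $\int c\,w$ by \eqref{w}. It follows first that $|\dot Z|\le C$, and then that
\begin{equation}\label{ode}
|\dot Z_{i,1}-F_{i,1}(Z_1,\dots,Z_N)|\le C\delta^2,\qquad|\dot Z_{i,2}-F_{i,2}(Z_1,\dots,Z_N)|\le Cb_i .
\end{equation}
Between the configurations $(z_j)$ and $(Z_j)$, all first derivatives of $F_i$ are bounded. Moreover, the first derivatives of $F_{i,2}$ and the horizontal derivatives of $F_{i,1}$ are $O((1+t)^{-3})$. So \eqref{B1} and \eqref{ode} give $|\dot Z_i-\dot z_i|\le C\delta$.

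\step{Step 4.} Integrability of the errors.

We claim that for $t\le T$,
\begin{equation}\label{integrable}
\int_0^Tb_i\,dt\le C\delta^2,\qquad\|c_i-\chi_i\theta_i\|_{L^1}\le\|\zeta\|_{L^1}+\sum_{j\text{ ahead of }i}n_j(t).
\end{equation}

For $t\le T_0$ we use the confinement argument of \cite{MP}. Let $0<r_1<r_0$ be fixed. By \eqref{nu}, on $\{r_1\le|x-Z_j|\le r_0\}$ we have $u=\sum_l\Gamma_lK(\cdot,Z_l)+o(1)$ as $\delta\to0$. The part of this field that is singular at $Z_j$ is orthogonal to $x-Z_j$. The rest equals $F_j(Z_1,\dots,Z_N)+O(|x-Z_j|)$. By \eqref{ode}, a particle in this annulus satisfies
\[
\tfrac d{dt}|x-Z_j|\le C_2|x-Z_j|,
\]
with $C_2$ independent of $r_1$, once $\delta$ is small in terms of $r_1$. Taking $r_1=\frac12r_0e^{-C_2T_0}$, we find that $\theta_j(t)$ is supported in $B(Z_j(t),r_0)$ for $t\le\min\{T,T_0\}$. Since $b_i\le C\delta^2$, this proves \eqref{integrable} on that interval.

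On $[T_0,T]$ we apply Corollary \ref{cor:mass} with $X_j=Z_{j,1}$ and with $T_0$ as the initial time. The first two conditions in \eqref{S} follow from \eqref{B1} and Step 3. Outside the triangles, the distance to each $B(Z_j,\sqrt\delta)$ is at least $R/4$. Hence $|u|\le v/20+I[\nu]\le v/10$ there. Also $\supp\theta_j(T_0)\subset\calT_j(T_0)$ and $m_j\le n_j$.

Since $\supp\chi_i\subset\{d_i<\ell\}$, the second claim in \eqref{integrable} follows. For the first, note that $|y-Z_i|\ge2R$ implies $R\le d_i\le C|y-Z_i|$, and that $\nu\le f_i+|\theta_i|$. Splitting the integral at $d_i=\ell$, we obtain
\[
\int_{T_0}^Tb_i\,dt\le C\delta^2+C\big(\beta_i(T)+m_i(T)\big)+C\sup_t\|\nu\|_{L^1}\int_0^\infty\ell^{-2}dt\le C\delta^2 .
\]

We can now improve \eqref{B1}. Let $y_i:=Z_i-z_i$ and
\[
Y(t):=\sup_{s\le t}\max_i\Big(|y_{i,2}(s)|+\frac{|y_{i,1}(s)|}{1+s}\Big).
\]
By \eqref{ode} and the bounds on the derivatives of $F_i$,
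\[
|\dot y_{i,2}|\le\frac{CY}{(1+t)^2}+Cb_i,\qquad|\dot y_{i,1}|\le C\max_j|y_{j,2}|+\frac{CY}{(1+t)^2}+C\delta^2 .
\]
Integrate the first inequality, insert the result in the second, and integrate again. This gives $Y(t)\le C\delta^2+C\int_0^t(1+s)^{-2}Y\,ds$. By Gr\"onwall's lemma, $Y\le C\delta^2$, and then $|\dot y_i|\le C\delta^2$. This proves \eqref{position} and improves \eqref{B1}.

\step{Step 5.} Almost conservation of each self-energy.

We use the notation of Step 3. Since $u=\nabla^\perp(\psi[c]+\Psi)+w$ on $\supp c$,
\[
\frac d{dt}\Big(E[c]+\int c\,\Psi\Big)=\int c\,\partial_t\Psi+\int g\,(\psi[c]+\Psi)+\int c\,w\cdot\nabla(\psi[c]+\Psi).
\]
On $\supp g$, the function $\psi[c]+\Psi$ is bounded. By \eqref{taylor}, \eqref{far} and \eqref{w}, the right side equals $\Gamma(\partial_t\Psi)(t,Z)+O(b)$.

Now let $H(t,x):=\frac{\Gamma^2}{4\pi}\log(2x_2)+\Gamma\Psi(t,x)$. At $x=Z$ we have $\nabla^\perp H=\Gamma F_i$, and hence $\nabla H\cdot F_i=0$. We also have $|\partial_1H|\le C(1+t)^{-2}$ and $|\partial_2H|\le C$ there. Thus \eqref{ode} gives
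\[
\frac d{dt}H(t,Z)=\Gamma(\partial_t\Psi)(t,Z)+\nabla H\cdot(\dot Z-F_i)=\Gamma(\partial_t\Psi)(t,Z)+O(b).
\]
By \eqref{integrable}, the quantity $E[c]+\int c\,\Psi-H(t,Z)$ varies by at most $C\delta^2$ on $[0,T]$.

On the other hand,
\[
E[c]=\frac1{4\pi}\calE[c]+\frac1{4\pi}\iint c(x)c(y)\log|x-\bar y|\,dxdy,
\]
and the double integral equals $\Gamma^2\log(2Z_2)+O(\delta^2)$. To see this, use \eqref{taylor} for the $c'$--$c'$ interaction, and $|\log|x-\bar y||\le C+|x-y|^{-1}$ for the terms involving $c''$. Also $\int c\,\Psi=\Gamma\Psi(t,Z)+O(\delta^2)$. We conclude that
\begin{equation}\label{selfenergy}
|\calE[c_i(t)]-\calE[c_i(0)]|\le C\delta^2\quad\text{for }0\le t\le T .
\end{equation}

\step{Step 6.} Closing the bootstrap.

We prove $n_i\le C\sigma$ by induction, in order of decreasing $|V_i|$. Assume this bound for all $j$ ahead of $i$. Then \eqref{integrable} and \eqref{H3} give $\|c_i-\chi_i\theta_i\|_{L^1}\le C\sigma$.

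Take $D=8R$ and $k(s)=\log_+(D/s)$. If $\|f\|_{L^1}\le C$ and $\|f\|_{L^\infty}\le C\delta^{-2}$, then $\|k(|\cdot|)*f\|_{L^\infty}\le C|\log\delta|$. Hence
\[
|\calE_k[c_i]-\calE_k[\chi_i\theta_i]|\le C\sigma|\log\delta|=C\delta^2 .
\]
Since $\supp\chi_i$ has diameter at most $D$, we have $\calE_k[c_i]=\calE[c_i]+\Gamma_i^2\log D+O(\delta^2)$. Finally, $k\ge0$ and $\theta_i$ has one sign. Combining these facts with \eqref{selfenergy} and \eqref{H2},
\[
\calE_k[\theta_i(t)]\ge\calE_k[\chi_i\theta_i(t)]\ge\calE_k[\theta_i(0)]-C\delta^2\ge\Gamma_i^2\calE_k[\rho_i^*]-C\delta^2 .
\]
So Lemma \ref{lem:static} applies to $\theta_i(t)/\Gamma_i$ and provides a point $a$.

By \eqref{B2}, $|a-Z_i|\le2\sqrt\delta$. Hence $\chi_i=1$ on $B(a,9\delta)$, and $|x-a|\le D$ on $\supp\chi_i$. Using \eqref{Zdef} and the radial symmetry of $\rho_i^*$,
\[
\gamma_i(Z_i-a)=\int c_i\,(x-a)\,dx=\int_{B(a,9\delta)}\big(\theta_i-\Gamma_i\rho_i^*(\cdot-a)\big)(x-a)\,dx+O(\sigma)=O(\delta^2).
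\]
The second estimate of Lemma \ref{lem:static} now gives
\[
n_i\le C\sigma,\qquad\int|\theta_i|\min\{|x-Z_i|,1\}^2dx\le100|\Gamma_i|\delta^2+C\sigma .
\]
This completes the induction, and improves \eqref{B2} for small $\delta$. Therefore the bootstrap hypotheses hold for all $t\ge0$.

By the coarea formula, $\rho_i^*$ has total variation at most $2\pi A\delta^{-1}$. So replacing $a$ by $Z_i$ in $\rho_i^*(\cdot-a)$ costs at most $C\delta$ in $L^1$. The first estimate of Lemma \ref{lem:static} and \eqref{H3} then give \eqref{shape}.\qed

\subsection{Proof of Corollary \ref{cor:quad}}
For $t\ge0$, apply Theorem \ref{thm:conc} to the two mirror-image vortices, with $2A$ in place of $A$. Let $Z(t)$ be the center of the right one. The orbit $\mathcal O(p)$ is the graph $x_2=(h^{-2}-x_1^{-2})^{-1/2}$, where $h^{-2}=p_1^{-2}+p_2^{-2}$. Its slope is $O(x_1^{-3})$ for $x_1\ge(p_1+h)/2$, and the horizontal position of the point vortex is comparable to $1+t$. Thus \eqref{position} gives $\operatorname{dist}(Z(t),\mathcal O(p))\le C\delta^2$, and \eqref{shape} gives the other estimate.

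For $t\le0$ we use the reflection from \cite{CJY}. The function $\omg(-t,x_2,x_1)$ is again an odd-odd solution, and its data satisfy the hypotheses at $(p_2,p_1)$. Since $\mathcal O(p)$ is symmetric about the diagonal, the case $t\ge0$ for this solution finishes the proof.\qed

\begin{thebibliography}{99}
\bibitem{AC} K. Abe and K. Choi, Stability of Lamb dipoles, \emph{Arch. Ration. Mech. Anal.} 244 (2022), 877--917.
\bibitem{ACJ} K. Abe, K. Choi and I.-J. Jeong, Stability of Lamb dipoles for odd-symmetric and non-negative initial disturbances without the finite mass condition, arXiv:2510.00539.
\bibitem{ACJQ} K. Abe, K. Choi, I.-J. Jeong and G. Qin, Lamb dipole stability without sign condition, arXiv:2609.33578.
\bibitem{AJY} K. Abe, I.-J. Jeong and Y. Yao, Stability for multiple Lamb dipoles, arXiv:2507.16474.
\bibitem{Bu} G. R. Burton, Isoperimetric properties of Lamb's circular vortex-pair, \emph{J. Math. Fluid Mech.} 7 (2005), S68--S80.
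\bibitem{BNL} G. R. Burton, H. J. Nussenzveig Lopes and M. C. Lopes Filho, Nonlinear stability for steady vortex pairs, \emph{Comm. Math. Phys.} 324 (2013), 445--463.
\bibitem{CW} D. Cao and G. Wang, Global persistence of nearly radial concentrated vortices in a bounded domain, arXiv:2609.00645.
\bibitem{CJY} K. Choi, I.-J. Jeong and Y. Yao, Stability of vortex quadrupoles with odd-odd symmetry, arXiv:2409.19822.
\bibitem{DPMP} J. D\'avila, M. del Pino, M. Musso and S. Parmeshwar, Global in time vortex configurations for the 2D Euler equations, arXiv:2310.07238.
\bibitem{De} J.-M. Delort, Existence de nappes de tourbillon en dimension deux, \emph{J. Amer. Math. Soc.} 4 (1991), 553--586.
\bibitem{ISG} D. Iftimie, T. C. Sideris and P. Gamblin, On the evolution of compactly supported planar vorticity, \emph{Comm. Partial Differential Equations} 24 (1999), 1709--1730.
\bibitem{LSZ} Z. Li, P. Song and T. Zhou, On the stability of Lamb--Chaplygin dipole for the 2D Euler equation, arXiv:2605.01491.
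\bibitem{LL} E. H. Lieb and M. Loss, \emph{Analysis}, 2nd ed., Amer. Math. Soc., 2001.
\bibitem{MP} C. Marchioro and M. Pulvirenti, Vortices and localization in Euler flows, \emph{Comm. Math. Phys.} 154 (1993), 49--61.
\bibitem{MMT} Y. Martel, F. Merle and T.-P. Tsai, Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations, \emph{Comm. Math. Phys.} 231 (2002), 347--373.
\bibitem{Me} D. Meyer, Long time confinement of multiple concentrated vortices, arXiv:2506.01477.
\bibitem{Min} C. Min, Symmetric head-on collision of two Lamb dipoles, arXiv:2611.35162.
\bibitem{Sch} S. Schochet, The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation, \emph{Comm. Partial Differential Equations} 20 (1995), 1077--1104.
\bibitem{Tu} B. Turkington, On the evolution of a concentrated vortex in an ideal fluid, \emph{Arch. Ration. Mech. Anal.} 97 (1987), 75--87.
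\bibitem{YY} X. Yan and Y. Yao, Sharp stability for the interaction energy, \emph{Arch. Ration. Mech. Anal.} 246 (2022), 603--629.
\bibitem{Zb} S. Zbarsky, From point vortices to vortex patches in self-similar expanding configurations, \emph{Comm. Math. Phys.} 388 (2021), 707--733.
\end{thebibliography}

\end{document}
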